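# Real morsifications of equivalent plane curve singularities have mutation equivalent quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A real morsification of a plane curve singularity determines a quiver. Fomin, Pylyavskyy, Shustin and Thurston conjectured that the mutation class of this quiver depends only on the complex topological type of the singularity. We prove this for every singularity, every real form and every morsification. The proof turns the vertices of the quiver into loops of a singular Legendrian and moves each loop onto a vertical line of a front, where it is described by a finitely generated dg-algebra. The torus of the morsification then becomes the open ruling stratum of the front, and a Reidemeister move changes that stratum by at most one mutation.

## 1. Introduction

A real morsification of an isolated plane curve singularity is a real nodal deformation with the largest possible number of real hyperbolic nodes. Its real locus is a *divide* $D$, whose nodes and regions are the vertices of a quiver $Q(D)$. One complex singularity usually has several real forms and many morsifications. The main conjecture of Fomin–Pylyavskyy–Shustin–Thurston [FPST22, Conjecture 5.5] says that the following are equivalent for two real morsifications:

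1. the singularities have the same complex topological type;
2. the quivers are mutation equivalent.

In [FPST22] the conjecture was proved for simple singularities, and (1)⇒(2) was proved under two further assumptions. Both divides must be *malleable*, meaning that triangle moves make them scannable, and the resulting braids must be positively isotopic. That these assumptions always hold was left as a conjecture. Casals studied the Legendrian link and the Lagrangian skeleton of a morsification in [Cas22], and recently proved (2)⇒(1) for irreducible singularities with malleable divides [Cas26].

In this paper we prove (1)⇒(2) with no assumptions. We do not prove that algebraic divides are malleable, and we do not treat (2)⇒(1) for reducible singularities.

The method uses a finite algebra that also appears in Bäcke's work on singular Legendrians [Bäc23]. There, the singularities are first moved onto a vertical line of the front. Each is then replaced by the finitely generated algebra of the strands crossing that line. We apply two loosely analogous steps to the vertices of $Q(D)$. Each vertex gives a Legendrian unknot, and we make these unknots the loops of a chain of handcuffs, which is a singular Legendrian. Once a loop sits on a vertical line, the condition it imposes on a sheaf can be read in the finite algebra. This connects an arbitrary divide to fronts, where Reidemeister moves are available.

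### Outline

The rest of Section 1 states the results. Section 2 reviews rulings and cluster structures and proves a criterion for two tori to differ by a mutation. Section 3 treats the Legendrian link of a divide. The main theorem is proved in Section 4, and Section 5 contains examples and consequences.

### 1.1. Mutation classes of morsifications

**Theorem 1.1.** *Let $D$ and $D'$ be the divides of real morsifications of two real isolated plane curve singularities. If the singularities have the same complex topological type, then $Q(D)$ and $Q(D')$ are mutation equivalent.*

Any number of branches is allowed, real or complex conjugate. The link of a singularity is the closure of a positive braid $\beta$, which has a *brick quiver* $Q_\beta$. Equivalent singularities have isotopic links, so Theorem 1.1 follows from the next statement.

**Theorem 1.2** (Theorem 4.4). *Let $D$ be the divide of a real morsification, and let $\beta$ be any positive braid word whose closure is the link of the singularity. Then $Q(D)$ is mutation equivalent to $Q_\beta$.*

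### 1.2. The torus of a divide

The divide has a Legendrian link $\Lambda_D$, whose moduli space of sheaves contains an open torus $T_D$ [STWZ19]. We show that $\Lambda_D$ is Legendrian isotopic to the rainbow closure of $\beta$, so this moduli space is a known cluster variety [SW21]. That alone is not enough, since an open torus in a cluster variety need not be a cluster torus a priori. The following result closes the gap.

**Theorem 1.3** (Propositions 4.1 and 4.3, and the proof of Theorem 4.4). *The link $\Lambda_D$ has a front in $\mathbb R^3$ for which $T_D$ is the open stratum of the ruling decomposition. This stratum is a cluster torus.*

The ruling decomposition is due to Henry–Rutherford [HR15] and Su [Su17]. Following an open stratum through local moves is modelled on the use of Deodhar tori for braid varieties in [GLSS22].

## 2. Fronts, rulings and cluster tori

In this section we collect what we need about sheaves and cluster algebras. The ground field is $\mathbb C$. We regard $S^*\mathbb R^2$ as the complement of a Legendrian unknot in $S^3=\partial B^4$, and $\mathbb R^3$ as the open subset of $S^*\mathbb R^2$ of covectors with positive $dz$-component.

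### 2.1. Sheaves

For a Legendrian link $\Lambda\subset S^*\mathbb R^2$, let $\mathrm{Sh}(\Lambda)$ be the dg category of compactly supported complexes of sheaves on $\mathbb R^2$ whose singular support at infinity lies in $\Lambda$.

**Theorem 2.1** ([GPS24a, GKS12]). *A Legendrian isotopy in $S^3$ between links $\Lambda,\Lambda'\subset S^*\mathbb R^2$ gives an equivalence $\mathrm{Sh}(\Lambda)\simeq \mathrm{Sh}(\Lambda')$ preserving microstalks up to shift. If the isotopy is a move of fronts in $\mathbb R^3$ supported in a vertical strip, the equivalence can be chosen not to change sheaves outside the strip.*

*Proof.* By [GPS24a, Theorem 1.1 and Section 6] and stop removal [GPS24b], $\mathrm{Sh}(\Lambda)$ is the category of modules over the partially wrapped Fukaya category $\mathcal W(B^4,\Lambda)$. The microstalks are the values on linking disks. This depends only on the isotopy class of $\Lambda$ in $S^3$. For the second statement, see [GKS12] and [STZ17, Section 4]. ∎

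Suppose that $\Lambda$ has a Maslov potential and $b$ base points, at least one on each component. Let $M(\Lambda)$ be the moduli functor of sheaves in $\mathrm{Sh}(\Lambda)$ whose microstalks have rank one in the degrees given by the potential, with the microstalks at the base points trivialized. Families over a commutative algebra are sheaves of modules over it. Theorem 2.1 identifies these functors when the potential and the base points are carried along the isotopy.

### 2.2. The finite model at a vertical line

Let $\pi$ be the front of a link in $\mathbb R^3$ whose cusps, crossings and base points have distinct $x$-coordinates. A *slice* is a vertical line missing these points. Number the strands meeting a slice from the top. The algebra of the slice has generators $a_{ij}$ for $i<j$, with
$$\partial a_{ij}=\sum_{i<k<j}\pm a_{kj}a_{ik}.$$
It appears in Sivek's bordered theory [Siv11], and it is the finite algebra that replaces a singularity in [Bäc23, Section 4].

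An augmentation of this algebra is a differential $d$ on the graded vector space with basis $e_1,e_2,\dots$, such that $de_i$ is a combination of the $e_j$ with $j>i$. A point of $M(\pi)$ restricts on each slice to such a complex. Here the trivialization at a base point is carried along $\Lambda$ to the next base point. The complex is acyclic and is well defined up to a unipotent triangular change of basis.

By [Bar94], such a change of basis brings $d$ to a unique normal form
$$de_i=c_i\,e_{\rho(i)}\quad\text{if } i<\rho(i),\qquad de_i=0\quad\text{otherwise}.$$
Here $\rho$ is a fixed point free involution, called the *pairing*, and the *coefficients* $c_i$ are nonzero.

A *block* is a set of consecutive strands. It spans a subquotient complex, and the normal form gives the following.

**Lemma 2.2.** *The complex of a block is acyclic if and only if the pairing preserves the block.*

### 2.3. The ruling decomposition

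A *ruling* of $\pi$ assigns a pairing to each slice. The upper strand of each pair has potential one higher than the lower strand. The two strands of a cusp are paired, and the two strands of a crossing are not. At a crossing the pairing either follows the strands or stays unchanged, and in the second case the crossing is a *switch*. A switch requires the two strands to have equal potentials, and the intervals joining them to their partners to be nested or disjoint. Put
$$j(\rho)=\#\{\text{switches}\}-\#\{\text{right cusps}\}.$$
The number of rulings with a given value of $j$ is a Legendrian isotopy invariant [CP05].

Build a complex on every slice by scanning $\pi$ from left to right.

- At a left cusp, add a summand $e_k\mapsto e_{k+1}$.
- At a base point, rescale a basis vector by a parameter $t\in\mathbb C^*$.
- At a crossing, require $\langle de_k,e_{k+1}\rangle=0$, replace $e_k$ by $e_k+ze_{k+1}$, and exchange the two vectors. The parameter $z\in\mathbb C$ is zero unless the potentials agree.
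- At a right cusp, require $\langle de_k,e_{k+1}\rangle=1$, and divide by the span of $e_k$ and $de_k$.

The parameters satisfying the requirements form the augmentation variety $V(\pi)$.

**Proposition 2.3** ([HR15, Su17, NRSSZ20, ABS22]). *There is a morphism $p:V(\pi)\to M(\pi)$ which is onto on $\mathbb C$-points and respects the complexes on slices. The pairings of every point form a ruling. The locus $V_\rho\subset V(\pi)$ with ruling $\rho$ satisfies*
$$V_\rho\cong H_\rho\times\mathbb A^{r(\rho)},$$
*where $H_\rho$ is a torus of dimension $j(\rho)+b$. The projection to $H_\rho$ is determined by the coefficients on the slices.*

*Proof.* For the morphism $p$, see [NRSSZ20, Section 7] and [ABS22]. The decomposition is proved in [HR15] and [Su17]. We recall the computation because we need the last assertion.

Fix the pairings to the left of a crossing between strands of equal potential. The normalizing change of basis can be chosen regularly, and it translates the parameter $z$. So we may assume that $d$ is in normal form.

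If the two intervals are interlaced, then for every $z$ the pairing and coefficients follow the strands. This contributes a factor $\mathbb A^1$. If the intervals are nested or disjoint, the same happens for $z=0$. A value $z\neq0$ gives a switch and multiplies the two coefficients by $\pm z^{\pm1}$. A base point multiplies one coefficient by $t^{\pm1}$.

Coefficients equal $1$ at left cusps and must equal $1$ at right cusps. Thus $H_\rho$ is cut out of the torus of switch and base point parameters by one monomial equation for each disk of the ruling. Up to signs, the equations describe rank one local systems on the surface made of these disks and one band for each switch, trivialized along the boundary minus the base points. The surface has Euler characteristic $-j(\rho)$, so $H_\rho$ is a torus of dimension $j(\rho)+b$. Each of its parameters is, up to sign, a ratio of two coefficients. ∎

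We call $M_\rho=p(V_\rho)$ the *stratum* of $\rho$. When $M(\pi)$ is a variety, the strata are irreducible constructible sets which partition it.

### 2.4. Positive braids

Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ be a positive word on $n$ strands in which every generator occurs. Its rainbow closure $\pi_\beta$ is the front obtained by closing it with $n$ nested arcs. Give it the potential for which all braid strands have the same value, and put one base point on each closing arc.

Let $B_i(z)$ be the identity matrix with the block $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ in rows and columns $i,i+1$. Let $X_\beta\subset\mathbb C^\ell$ be the open set where all leading principal minors of $B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell)$ are nonzero.

**Theorem 2.4** ([SW21], see also [GSW24]). *The functor $M(\pi_\beta)$ is represented by $X_\beta$. The ring $R=\mathcal O(X_\beta)$ is the upper cluster algebra of a seed of full rank. The $k$-th variable of this seed is the leading principal minor of size $i_k$ of $B_{i_1}(z_1)\cdots B_{i_k}(z_k)$, and the last variable belonging to each generator is frozen.*

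The mutable part of the quiver of this seed is the brick quiver $Q_\beta$. It has $m=\ell-n+1$ vertices. The torus of the seed is the locus where every partial product has nonzero leading minors, which is the stratum of the ruling that switches at every crossing.

A *cluster torus* is the torus of a seed obtained from this one by mutations. An *open torus* is any open subset of $X_\beta$ isomorphic to $(\mathbb C^*)^\ell$. The next two lemmas use factoriality in the manner of [GLS13].

**Lemma 2.5.** *Let $T$ be a cluster torus with mutable variables $x_1,\dots,x_m$ and exchange matrix $(b_{ik})$. Put $\hat y_k=\prod_i x_i^{b_{ik}}$, including the frozen variables in the product.*

1. *The $x_k$ are pairwise non-associate primes. Thus the components of $X_\beta\setminus T$ are the divisors $E_k=\{x_k=0\}$.*
2. *The character $\hat y_k$ is primitive. A character of $T$ which extends to a nonzero constant on $E_k$ is a power of $\hat y_k$.*
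3. *The complement of every open torus has $m$ components. In particular, no open torus properly contains another.*

*Proof.* The ring $R$ is factorial, being a localization of a polynomial ring. Let $L_k$ be the Laurent ring in all variables of the seed except $x_k$. The exchange relation is $x_kx_k'=P_k$, where $P_k$ is a monomial times $1+\hat y_k$. By full rank, $P_k$ is not a unit of $L_k$.

A factor of $x_k$ is a unit on $T$, hence a Laurent monomial. It is regular on the adjacent tori, so the mutable variables occur in it with nonnegative exponents. This proves (1). It also shows that the units of $R$ are scalar multiples of frozen monomials.

By [BFZ05, Lemma 4.1], inverting the variables other than $x_k$ turns $R$ into $L_k[x_k,x_k']$. The quotient by the prime $x_k$ is $(L_k/P_k)[x_k']$, which must be a domain. So $\hat y_k$ is primitive, and an open part of $E_k$ is $\{\hat y_k=-1\}\times\mathbb A^1$. This gives (2).

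The complement of an affine open set is a divisor. The primes defining its components freely generate the units of the open set modulo $R^\times$. For an open torus their number is therefore $\ell-\operatorname{rank}(R^\times/\mathbb C^*)=m$. ∎

**Lemma 2.6.** *Let $T$ be a cluster torus and $T'$ an open torus. If $T'\setminus T$ is empty or irreducible, then $T'$ is equal to $T$ or is obtained from it by one mutation.*

*Proof.* By hypothesis, at most one of the divisors $E_i$ meets $T'$. If none does, then $T'=T$ by Lemma 2.5(3). Suppose that $E_k$ does. Then the complement of $T'$ consists of the $E_i$ with $i\ne k$ and one more divisor $\{g=0\}$, with $g$ prime. The ring of a torus is spanned by its units, so
$$\mathcal O(T)=L_k[x_k^{\pm1}],\qquad \mathcal O(T')=L_k[g^{\pm1}].$$
Thus $g$ is a Laurent polynomial in $x_k$ which generates the same field over $\operatorname{Frac}L_k$. It follows that $g=a+cx_k$ or $g=a+c/x_k$, with $a,c\in L_k$ and $c\neq0$.

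In the first case, $x_k=(g-a)/c$ lies in $L_k[g^{\pm1}]$, so $c$ is a unit. The element $x_k'=cP_k/(g-a)$ also lies in this ring, so $a=0$. Then $x_k$ is a unit on $T'$, a contradiction.

In the second case, $x_k=c/(g-a)$ forces $a=0$, so $g=(c/P_k)x_k'$. Since $g\in R\subset L_k[x_k'^{\pm1}]$, we have $c/P_k\in L_k$. Hence $x_k'$ divides $g$ in $\mathcal O(T')$ and is a unit there. So $T'$ lies in the torus obtained by mutating at $k$, and it equals that torus by Lemma 2.5(3). ∎

## 3. The Legendrian link of a divide

In this section we recover $Q(D)$ from the boundary of the torus $T_D$, and show that the link $\Lambda_D$ is determined by its smooth type once its components have maximal Thurston–Bennequin numbers. Let $D$ be the divide of a real morsification with Milnor number $\mu$. If $\mu=1$, all quivers in question have one vertex, so we assume $\mu\ge2$.

### 3.1. The quiver and the link

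We follow [FPST22]. The *regions* of $D$ are the components of its complement which miss the boundary of the disk. Give the components of the complement alternating signs $\oplus$ and $\ominus$. The quiver $Q(D)$ has a vertex for each region and a vertex $\bullet$ for each node, which makes $\mu$ vertices in all. It has an arrow for each corner of a region and for each edge of $D$ separating two regions. The arrows are directed by the rule $\bullet\to\oplus\to\ominus\to\bullet$. The quiver is connected.

**Lemma 3.1.** *The quiver $Q(D)$ is mutation equivalent to its opposite.*

*Proof.* The nodes are pairwise non-adjacent. Mutate at all of them. This reverses the arrows at nodes, and creates an arrow $\ominus\to\oplus$ for each of the two ends of each edge separating two regions. One of these two cancels the old arrow of that edge, and the other is its reverse. ∎

Replace each node of $D$ by a small square, with one corner on each of the four half-edges. The result is a connected planar graph $G$, trivalent except for leaves in the outer face. Color a corner black if a $\oplus$ quadrant lies to the left of its outgoing half-edge, and white otherwise. Color the leaves so that $G$ is bipartite.

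The bounded faces of $G$ are the vertices of $Q(D)$. No edge has the same bounded face on both sides, so each such face $v$ is bounded by a simple cycle $Z_v$, which we orient counterclockwise. Define $q_{uv}$ by counting the edges of $Z_v$ which also lie on $Z_u$. An edge counts $+1$ if $Z_v$ runs along it from white to black, and $-1$ otherwise. Up to a global sign, $(q_{uv})$ is the exchange matrix of $Q(D)$.

The *alternating strand diagram* of $G$ has one crossing on each edge. Its complement has a region for each black vertex, each white vertex and each face. Co-orient the strands so that the structure maps of a sheaf go from black regions to faces, and from faces to white regions. The conormal lift is a Legendrian link $\Lambda_D\subset S^*\mathbb R^2$ [STWZ19]. As a smooth link in $S^3$, it is A'Campo's link of $D$ [FPST22, Sections 7–9], and hence the link of the singularity [A'C99].

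### 3.2. The torus and its boundary

Choose the potential on $\Lambda_D$ for which a sheaf vanishing on all faces has stalks in degree $0$ on black regions and in degree $-1$ on white regions. Let $T_D\subset M(\Lambda_D)$ be the open subfunctor where the stalks on all bounded faces vanish. Let $M_v$ be the open subfunctor where they vanish on all bounded faces except possibly $v$.

Part (1) below is from [STWZ19]. Part (2) is a form of the wall-crossing computation of [STW16].

**Proposition 3.2.**

1. *$T_D$ is a torus of dimension $\mu-1+b$. The holonomy $y_v$ around $Z_v$ is a primitive character of it.*
2. *Suppose that $M(\Lambda_D)$ is a variety. Then $D_v=M_v\setminus T_D$ is an irreducible divisor in $M_v$. The function $y_v$ extends to a nonzero constant on $D_v$, and $\operatorname{ord}_{D_u}y_v=q_{uv}$.*

*Proof.* We use the description of sheaves in [STZ17, Section 3]. A sheaf consists of a complex for each region, a map across each arc, and a homotopy at each crossing which makes the square of four maps cartesian.

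On $M_v$, every black or white region borders a face with zero stalk. So a black vertex $s$ carries a line $L_s$, and a white vertex $w$ carries a shifted line $L_w[1]$. At an edge $e$ with zero stalks on both sides, the homotopy is an isomorphism $f_e:L_w\to L_s$.

Hence $T_D$ is the torus of edge weights and base point trivializations, divided by the free action of the torus rescaling the lines. Its dimension is $\mu-1+b$. The alternating product $y_v$ of the weights on $Z_v$ is primitive. This proves (1).

Now let $N$ be the stalk on the face $v$, and let $e_1,\dots,e_{2k}$ be the edges of $Z_v$ in order. The datum at each of them is an exact triangle $L_s\to N\to L_w[1]$, with connecting map $f_e:L_w\to L_s$. At $e_1$ this is the same as an arbitrary map $f$, with $N=\operatorname{Cone}(f)$.

Each of $e_2,\dots,e_{2k-1}$ shares one map with the preceding triangle and brings one new vertex. Its datum is therefore an isomorphism between the new line and the previous line of the same color. Under these isomorphisms, $f_{e_i}=\pm f$.

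At $e_{2k}$ both maps are already given, and only a null-homotopy of their composite remains to be chosen. It differs from the one at $e_1$ by an arbitrary map $h:L_s\to L_w$. With a suitable sign for $h$, the induced map from $\operatorname{Cone}(L_s\to N)=L_w[1]$ to $L_w[1]$ is $1+fh$. So the triangle is exact if and only if $1+fh$ is invertible, and then $f_{e_{2k}}=\pm f(1+fh)^{-1}$.

After trivializing all the lines, we obtain a torsor under a torus
$$Y=\{(f,h):1+fh\neq0\}\times(\mathbb C^*)^{r}\longrightarrow M_v$$
for some $r$. The preimage of $T_D$ is $\{f\ne0\}$, so $D_v$ is an irreducible divisor, and orders along it can be computed on $Y$. There the weight $f_e$ is $f$ times a unit when $e\in Z_v$, and is a unit otherwise. Also $y_v=\pm(1+fh)^{\pm1}$. This proves (2). ∎

### 3.3. Maximal representatives of algebraic links

By Bennequin's inequality, a Legendrian representative of a branch $K$ has $tb\le\mu(K)-1$. Call a representative of an algebraic link *maximal* if equality holds for every component. The rainbow closure of a positive braid is maximal.

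The following uniqueness statement appears in [Cas22], where it is derived from the classification of iterated torus knots. We give a proof for any number of components, using the cabling argument of [EH05, CEM24].

**Proposition 3.3.** *Two maximal representatives of an algebraic link are Legendrian isotopic, by an isotopy respecting the labels of the components.*

*Proof.* Choose coordinates in which $x=0$ is not tangent to the curve, and use induction on the number of Puiseux roots $y=\varphi(x)$. For one root the link $L$ is an unknot, and the claim is in [EF09].

*Reduction to one cable.* Let $\alpha\ge1$ be the largest order of contact between two distinct roots, and truncate all roots after the exponent $\alpha$. Take two roots with contact $\alpha$. The roots sharing their terms of lower order have the form $\psi_0+cx^\alpha$.

If the nonzero values of $c$ give at least two branches, move one of these branches close to another, and call the latter $K$. Otherwise let $K$ be the branch $\psi_0$. In both cases, $L$ is obtained from an algebraic link $L_0\supset K$ with fewer roots, either by adding a branch $K'$ or by replacing $K$ with $K'$. Here $K'$ has a root $\psi+\varepsilon x^\alpha$, where $\psi$ is a root of $K$. So $K'$ is a $(p,q)$-cable on the boundary of a tubular neighborhood of $K$ which misses the other components.

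Let $\psi=\psi_1,\dots,\psi_\nu$ be the roots of $K$. The number $q$ is the intersection multiplicity of $K$ and $K'$. Using $\mu(K)+\nu-1=\nu\sum_{i>1}\operatorname{ord}(\psi-\psi_i)$, we find
$$\frac qp=\nu\Big(\alpha+\sum_{i>1}\operatorname{ord}(\psi-\psi_i)\Big)=\nu\alpha+\mu(K)+\nu-1 .$$
With $\tau=\mu(K)-1$, this gives $q/p\ge\tau+2$. The genus formula for cables gives $\mu(K')-1=pq-(q-p\tau)$.

*The cabling torus.* In a maximal representative of $L$, choose a solid torus $N$ as above with $K'\subset\partial N$. The twisting of $K'$ relative to $\partial N$ is $-(q-p\tau)<0$, so $\partial N$ can be made convex relative to $K'$. Suppose that it has $2k$ dividing curves of slope $a/c$, with $c\geq 0$. They meet $K'$ in $2(q-p\tau)$ points, so
$$k\,|qc-pa|\le q-p\tau. \tag{3.1}$$

Tightness gives $c\ge1$. By [Hon00], $N$ contains a Legendrian core with $tb=\lfloor a/c\rfloor$. Bennequin's inequality then gives $a/c<\tau+1$. If $c\ge2$, we get
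$$|qc-pa|>2p\,(q/p-\tau-1)\ge q-p\tau,$$
which contradicts (3.1). Thus $c=1$ and $a\le\tau$. Now (3.1) forces $a=\tau$ and $k=1$, and $K'$ meets the dividing set minimally.

By [Hon00], $N$ is a standard neighborhood of a Legendrian knot $K_0$ with $tb=\tau$. If $K$ is a component of $L$, we can take $K_0=K$. Indeed, the layer between $\partial N$ and a standard neighborhood of $K$ has equal boundary slopes and cannot rotate, so it is an invariant neighborhood of a convex torus.

*Conclusion.* The knot $K_0$ and the components outside $N$ form a maximal representative of $L_0$, which is unique by induction. Using the invariant layer and Giroux flexibility, we can move $K'$ within a neighborhood of $N$, missing $K_0$, to a ruling curve of slope $q/p$ on a small standard neighborhood of $K_0$. Any two such ruling curves are Legendrian isotopic on that torus. This proves uniqueness for $L$. ∎

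## 4. Opening the faces

We now carry out the two steps described in the introduction and prove the main theorem.

### 4.1. Moving the faces onto vertical lines

**Proposition 4.1.** *There is a front $\pi$, Legendrian isotopic to $\Lambda_D$ in $S^3$, and an isomorphism $M(\Lambda_D)\cong M(\pi)$ under which $T_D$ is a union of strata.*

*Proof.* Choose a point $p_v$ in each bounded face, away from the strands. Let $U_v=S^*_{p_v}\mathbb R^2$, and let $K_v\in\mathrm{Sh}(U_v)$ be the skyscraper sheaf at $p_v$. For $F\in\mathrm{Sh}(\Lambda_D)$, the complex $\operatorname{Hom}(K_v,F)$ is a shift of the stalk of $F$ on the face $v$. The union $U$ of the $U_v$ is a smoothly trivial link of unknots with $tb=-1$. It is therefore the standard Legendrian unlink [EF09].

Let $\Gamma$ be the following singular Legendrian. Its front consists of $\mu$ standard unknots $S_v$ of height $1$, placed side by side along the $x$-axis and joined cusp to cusp by horizontal segments. For $\mu=2$ it is a handcuff graph, as in [Bäc23, Section 5.1]. Its ribbon is a boundary connected sum of positive Hopf bands, and is a page of an open book supporting the standard contact structure.

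Let $\Gamma'$ be a small upward translate of $\Gamma$. The two halves of the open book are standard neighborhoods of $\Gamma$ and $\Gamma'$ [Gir02]. Each half has a contact vector field contracting it onto its graph. So every compact subset of $S^3\setminus\Gamma'$ can be moved into any neighborhood of $\Gamma$ by a contact isotopy fixing $\Gamma'$.

Move $\Lambda_D\cup U$ so that the $U_v$ are the loops of $\Gamma'$. By general position, we may assume that $\Lambda_D$ misses $\Gamma'$. Then push $\Lambda_D$ into a thin neighborhood of $\Gamma$, and let $\pi$ be its front. After a perturbation, the vertical line through the center of each $S_v$ is a slice of $\pi$.

Next translate $U_v$ upward until it is $3/4$ above $S_v$, and then compress it horizontally toward this slice. The front of $U_v$ never becomes tangent to that of $\Gamma$. During the compression its lower arc crosses the upper arc of $S_v$ with slope of the opposite sign, bounded away from zero. Hence this isotopy avoids a fixed neighborhood of $\Gamma$, and we may assume that it avoids $\pi$.

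At the end, $\pi$ has no cusps or crossings over the $x$-range of $U_v$. The strands of $\pi$ near the top of $S_v$ form a block $I_v$. They cross the lower arc of $U_v$ twice and pass below its cusps, and no other strands meet $U_v$.

Apply Theorem 2.1 to the link $\Lambda_D\cup U$. The equivalence preserves microstalks, so it restricts to $\mathrm{Sh}(\Lambda_D)\simeq\mathrm{Sh}(\pi)$. It takes $K_v$ to a sheaf of microlocal rank one on the new $U_v$. This is a shift of the constant sheaf on the half-open region bounded by the front of $U_v$.

Near that region, a sheaf $F\in\mathrm{Sh}(\pi)$ is pulled back from the slice by projection along the strands. The compactly supported pushforward of $K_v$ under this projection is built from two half-open intervals. The first runs from the bottom of $U_v$ to the level of its cusps and contains exactly the block $I_v$. The second lies above it and contains no strands. By adjunction, $\operatorname{Hom}(K_v,F)$ is a shift of the complex of $I_v$.

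Thus $T_D$ is the locus where all the blocks $I_v$ are acyclic. By Lemma 2.2, this condition depends only on the ruling. ∎

### 4.2. The open stratum

In this subsection $\pi$ is a front joined to $\pi_\beta$ by a Legendrian isotopy which respects potentials and base points. We use the isotopy to identify $M(\pi)$ with $X_\beta$.

**Lemma 4.2.** *One of the strata of $\pi$ is an open torus. We denote it by $T(\pi)$.*

*Proof.* The front $\pi_\beta$ has a ruling with $j=\ell-n$. By [CP05], $\pi$ also has such a ruling $\rho$. Since $b=n$, we have $\dim H_\rho=\ell=\dim X_\beta$.

Let $s:H_\rho\to X_\beta$ be the restriction of $p$ to $H_\rho\times\{0\}$. The coefficients on slices are invariants of a point of $X_\beta$, so $s$ is injective by Proposition 2.3. By Zariski's main theorem it is an open immersion.

On the dense open set $p^{-1}(s(H_\rho))$ of $V_\rho$, comparing coefficients gives $p(\lambda,z)=s(\lambda)$. This identity therefore holds on all of $V_\rho$. Hence $M_\rho=s(H_\rho)$. ∎

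**Proposition 4.3.** *$T(\pi)$ is a cluster torus.*

*Proof.* The claim holds for $\pi_\beta$. A generic isotopy is a sequence of moves, each supported in a vertical strip. These are the three Reidemeister moves and the exchanges of $x$-coordinates of two cusps or crossings. Sliding a base point does not change the underlying sheaves, so it does not affect the strata.

We first show that, on either side of a move, at most two rulings of the strip have prescribed pairings at its two ends. Cusps change the pairing in a determined way, read from either side. Whether a crossing is a switch is determined by the pairings next to it. So the claim is clear when the strip has at most two crossings, since the choice at the first crossing determines the ruling.

The remaining case is $\sigma_k\sigma_{k+1}\sigma_k$, or symmetrically $\sigma_{k+1}\sigma_k\sigma_{k+1}$.

- Suppose that none of the three strands are paired with each other. The end pairings then determine the permutation in $S_3$ given by the crossings which are not switches. Each permutation is the product of at most two subwords of $s_1s_2s_1$.
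- Suppose that two of them are paired with each other. On the two inner slices these must be the top and bottom strands, since the strands of a crossing cannot be paired. So the ruling is unique.

This proves the claim.

Now let $\pi$ and $\pi'$ differ by one move, and suppose that $T=T(\pi)$ is a cluster torus. Put $T'=T(\pi')$. The two tori meet, and the move does not change sheaves outside the strip. Hence all points of $T\cup T'$ have the same pairings outside the strip.

By the claim, $T'\setminus T$ lies in a single stratum $M_{\rho}$ of $\pi$ different from $T$, unless it is empty. So $T'\setminus T=T'\cap M_\rho$ is open in an irreducible set. Lemma 2.6 now shows that $T'$ is a cluster torus. ∎

### 4.3. Proof of the main theorem

**Theorem 4.4.** *Let $D$ be the divide of a real morsification, and let $\beta$ be a positive braid word whose closure is the link of the singularity. Then $Q(D)$ is mutation equivalent to $Q_\beta$.*

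*Proof.* The link is not split, so every generator occurs in $\beta$. The braid surface is the Milnor fiber, so $m=\ell-n+1=\mu$. Let $\pi$ be the front of Proposition 4.1.

*The isotopy.* Since $T_D$ is nonempty, $\pi$ has a ruling. By [Rut06], its Thurston–Bennequin number is maximal in its smooth link type. The total number is the sum of the numbers of the components and twice the linking numbers. Comparing with $\pi_\beta$, we see that $\pi$ is maximal in the sense of Section 3.3. By Proposition 3.3, it is Legendrian isotopic to $\pi_\beta$. Give $\pi$ and $\Lambda_D$ the $n$ base points coming from $\pi_\beta$.

*The potential.* We must check that the isotopy takes the potential of $\Lambda_D$ to the standard one. The torus $T_D$ is a finite union of strata, so some $V_\rho=H_\rho\times\mathbb A^{r}$ dominates it. Characters of $T_D$ pull back to units, so this map factors through $H_\rho$. Therefore
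$$j(\rho)+n\ge\dim T_D=\mu-1+n,$$
that is, $j(\rho)\ge\ell-n$. By [CP05], $\pi_\beta$ has such a ruling for the transported potential. It has $\ell$ crossings and $n$ right cusps, so every crossing is a switch. All braid strands thus have the same potential, as required. Hence $M(\Lambda_D)\cong X_\beta$.

*The torus.* The open torus $T_D$ is a union of strata, so it contains $T(\pi)$. By Lemma 2.5(3) the two are equal. By Proposition 4.3, $T_D$ is the torus of a seed. The mutable exchange matrix $(b_{uv})$ of this seed is mutation equivalent to that of $Q_\beta$.

*The quiver.* The closures of the $\mu$ divisors $D_v$ of Proposition 3.2 are distinct, since on $D_v$ the only face with nonzero stalk is $v$. They are therefore all the $m=\mu$ components of $X_\beta\setminus T_D$. Label the mutable variables so that $E_v=\overline{D_v}$.

The character $y_v$ is primitive and constant on $E_v$. By Lemma 2.5(2), it is a scalar multiple of $\hat y_v^{\,\epsilon_v}$ with $\epsilon_v=\pm1$. Taking orders along $E_u$ gives
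$$q_{uv}=\epsilon_v\,b_{uv}.$$
Both matrices are skew-symmetric, so $\epsilon_u=\epsilon_v$ whenever $q_{uv}\neq0$. Since $Q(D)$ is connected, all the signs agree. Thus $Q(D)$ or its opposite is mutation equivalent to $Q_\beta$, and Lemma 3.1 completes the proof. ∎

## 5. Examples and consequences

We end with the smallest instances of the construction and two applications.

**Example 5.1.** For $\beta=\sigma_1^2$ we have $X_\beta=\{z_1z_2\ne1\}$. The two rulings give the strata $\{z_1\neq0\}$ and $\{z_1=0\}$. The mutable variable is $z_1$, the frozen one is $z_1z_2-1$, and mutation replaces $z_1$ by $z_2$. Up to a sign, this surface is the first factor of $Y$ in the proof of Proposition 3.2. So every face of every divide has the Hopf link as its local model.

**Example 5.2.** In a rainbow closure, consider a strip containing $\sigma_1\sigma_2\sigma_1$, with the nested pairing at both ends. It has two rulings. One switches at all three crossings, and the other only at the middle one. The second ruling gives the divisor that is exchanged when the word is changed to $\sigma_2\sigma_1\sigma_2$.

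**Example 5.3.** Four transverse smooth branches have three real forms, with zero, one or two pairs of conjugate branches. Their morsifications include four lines, a circle with two lines, and two ellipses [FPST22, Section 1]. Theorem 4.4 places the quivers of all morsifications of all three forms in the mutation class of $Q_\beta$ for $\beta=(\sigma_1\sigma_2\sigma_3)^4$.

**Corollary 5.4.** *The quiver of every real morsification has a reddening sequence.*

*Proof.* Brick quivers have maximal green sequences [SW21], and the existence of a reddening sequence is invariant under mutation [Mul16]. ∎

**Corollary 5.5.** *Two real morsifications of irreducible singularities have mutation equivalent quivers if and only if the singularities have the same topological type.*

*Proof.* One direction is Theorem 1.1. For the other, every irreducible topological type has a morsification with a scannable divide [CoP00]. By Theorem 1.1, we may replace both divides by such ones. They are malleable, so [Cas26] applies. ∎
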